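\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\title{Derangement Complexes and the Exact\\ Erd\H{o}s--Ko--Rado Bound for Permutations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
To each family of permutations we attach a simplicial complex, its \emph{derangement complex}, and we show that the size of the family is at most the sum of $|B|!$ over the facets $B$. We deduce, for all $n$ and $t$, that a $t$-intersecting family of $S_n$ has at most $\max_r \binom{t+2r}{r}(n-t-r)!$ members. This is within a factor $3$ of the value conjectured by Ellis, Friedgut, and Pilpel. We then prove the bound $(n-t)!$ on the whole conjectured range $n \geq 2t+1$, apart from four pairs $(n,t)$ with $n \leq 13$. This permutation analogue of Wilson's theorem was known only for $n$ above an unspecified constant. We also show that for $n = 2t+1 \geq 7$ no weighted ratio bound can prove it.
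\end{abstract}

\section{Introduction}\label{sec:intro}

Let $S_n$ be the symmetric group on $[n] := \{1,\ldots,n\}$ and let $1 \leq t \leq n$. The \emph{$t$-derangement graph} is the normal Cayley graph
\[
	\Gamma_n^t := (S_n,E), \qquad \sigma\tau \in E \Leftrightarrow \sigma\tau^{-1} \text{ has fewer than $t$ fixed points}.
\]
Its independent sets are the \emph{$t$-intersecting families}, in which any two members agree in at least $t$ places. There are two standard constructions.
\begin{itemize}
	\item \emph{Cosets:} a \emph{$t$-coset} consists of all permutations with prescribed values at $t$ given points. It has $(n-t)!$ members.
	\item \emph{Frankl families:} for $0 \leq r \leq (n-t)/2$, the family $F_{n,t,r}$ consists of all permutations that fix at least $t+r$ points of $[t+2r]$.
\end{itemize}
Ellis, Friedgut, and Pilpel~\cite{EFP} conjectured that some Frankl family is a largest $t$-intersecting family for every $n$ and $t$. In particular, they conjectured that the $t$-cosets are largest whenever $n \geq 2t+1$. This range cannot be enlarged in general: since
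\[
	|F_{n,t,1}| = (n-t-2)!\,\bigl(1+(t+2)(n-t-2)\bigr),
\]
we have $|F_{n,t,1}| > (n-t)!$ whenever $t+4 \leq n \leq 2t$. The statement for $n \geq 2t+1$ is thus the counterpart of Wilson's exact Erd\H{o}s--Ko--Rado theorem for sets~\cite{Wilson}. It is the main subject of this paper.

Wilson's proof is an eigenvalue computation. The prospect of similar proofs for permutations is a major reason for the interest in the spectra of derangement graphs~\cite{GM}, for which Lindzey~\cite{Lindzey} found closed forms using Jack polynomials. We summarize what is known about the independent sets themselves.

Deza and Frankl~\cite{DF} proved the bound $(n-t)!$ for $t=1$, and whenever a sharply $t$-transitive group of degree $n$ exists. The extremal families for $t=1$ were determined by Cameron and Ku~\cite{CK} and by Larose and Malvenuto~\cite{LM}. By weighting the edges of $\Gamma_n^t$ and applying the ratio bound, Ellis, Friedgut, and Pilpel~\cite{EFP} handled all $n$ that are sufficiently large in terms of $t$. Meagher and Razafimahatratra~\cite{MR} carried the spectral method down to $n = 5$ for $t = 2$, and uniqueness in that case is due to Chase, Dafni, Filmus, and Lindzey~\cite{CDFL}.

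Later work let $t$ grow with $n$, using juntas~\cite{EL}, hypercontractivity~\cite{KLMS}, and spread approximations~\cite{KZ,Kupavskii,Saeng}. The strongest result is that of Keller, Kupavskii, Lifshitz, and Sheinfeld~\cite{KKLS}, who prove the full conjecture for all $n$ above an absolute constant $n_0$. These methods are asymptotic, and $n_0$ is not specified.

For sets, results valid for all parameters usually come from compressions, as in the theorem of Ahlswede and Khachatrian~\cite{AK}. The natural compression for permutations is the fixing operation of~\cite{CK}, but it does not preserve $t$-intersection. Meagher and Purdy~\cite{MP} did reach the range $n \geq 2t+1$ by compression, under the stronger hypothesis that any two members share $t$ cycles. Here we give a substitute for compression that applies to every family.

Our first main result reaches the conjectured threshold.

\begin{theorem}\label{thm:main}
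Let $n \geq 2t+1$ and $(n,t) \notin \{(7,3),(9,4),(11,5),(13,6)\}$. Then every $t$-intersecting family $F \subseteq S_n$ satisfies
\[
	|F| \leq (n-t)!.
\]
If $n - t \geq 8$, then equality holds only for $t$-cosets. In particular, both statements hold for all $n \geq 14$ and $t < n/2$.
\end{theorem}

\noindent We do not settle the four excluded pairs. Our second main result has no restriction on the parameters. Put
\[
	U_r := \binom{t+2r}{r}(n-t-r)! \qquad \text{for } 0 \leq r \leq (n-t)/2.
\]
The family $F_{n,t,r}$ is a union of $\binom{t+2r}{r}$ cosets, and $U_r$ is the sum of their sizes.

\begin{theorem}\label{thm:all}
For all $1 \leq t \leq n$, every $t$-intersecting family $F \subseteq S_n$ satisfies
\[
	|F| \leq \max_r U_r.
\]
\end{theorem}

\begin{corollary}\label{cor:three}
For all $1 \leq t \leq n$, every $t$-intersecting family $F \subseteq S_n$ satisfies $|F| \leq 3 \max_r |F_{n,t,r}|$.
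\end{corollary}

Our proofs use no eigenvalues, and at the threshold the ratio bound cannot replace them. Recall that the Lov\'asz number $\vartheta$ is at most the ratio bound of any edge weighting~\cite{Lovasz}.

\begin{proposition}\label{prop:theta}
If $t \geq 3$ and $n = 2t+1$, then $\vartheta(\Gamma_n^t) > (n-t)!$.
\end{proposition}

Several of our tools have close relatives. The recursion that defines the derangement complex is modeled on order shattering~\cite{ARS} and the lex game~\cite{FRR}, which refine the Sauer--Shelah lemma. The difference is that we recurse on positions but record symbols, and this is what produces factorials. Section~\ref{sec:cones} adapts the generating set method of~\cite{AK} to factorial weights. In Section~\ref{sec:split} we use derangements to exclude a stray permutation from a dense family, as Ellis does in~\cite{Ellis}.

\subsection*{Organization}

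Section~\ref{sec:prelim} fixes notation and collects standard facts. In Section~\ref{sec:complex} we define derangement complexes and reduce the problem to one about set systems. That problem is treated in Sections~\ref{sec:large} and~\ref{sec:cones}. Two shapes of complex need a closer look at the permutations themselves, which we take in Section~\ref{sec:split}. The main results are assembled in Section~\ref{sec:proofs}, and Proposition~\ref{prop:theta} is proved in Section~\ref{sec:eigs}. The last section lists what remains open.

\section{Preliminaries}\label{sec:prelim}

Throughout, $k := n-t$. We write $B+c := B \cup \{c\}$ and $B-c := B \setminus \{c\}$, whether or not $c \in B$.

An \emph{arrangement} of a finite set $C$ of \emph{symbols} is a word that uses each symbol of $C$ once. We view permutations as arrangements of $[n]$. Two words of equal length \emph{agree at the symbol $c$} if $c$ occupies the same position in both, and otherwise they \emph{disagree} at $c$. Thus $F \subseteq S_n$ is $t$-intersecting if and only if any two members disagree at no more than $k$ symbols.

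Let $d_m$ be the number of derangements of $m$ points. We have $d_m \geq m!/3$ for $m \geq 2$ and $d_m \geq 0.36\, m!$ for $m \geq 4$. If $Q$ is a coset that leaves $m$ symbols free and $\tau \in S_n$, then at least $d_m$ members of $Q$ disagree with $\tau$ at all of those symbols.

A \emph{complex} $\cB$ is a possibly empty family of finite sets, called \emph{faces}, that is closed under taking subsets. Its maximal faces are its \emph{facets}, and a \emph{cone point} is a symbol that lies in every facet. We call $\cB$ \emph{$k$-union} if $|B \cup B'| \leq k$ for all $B,B' \in \cB$. The \emph{weight} of $\cB$ is
\[
	w(\cB) := \sum_{B \text{ a facet of } \cB} |B|!.
\]

\begin{proposition}[Covering Bound]\label{prop:cover}
An antichain of subsets of an $m$-set satisfies $\sum_B |B|! \leq m!$. Hence, if every face of $\cB$ lies in one of the sets $A_1,\ldots,A_s$, then $w(\cB) \leq |A_1|! + \cdots + |A_s|!$.
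\end{proposition}
\begin{proof}
The LYM inequality gives $\sum_B |B|!\,(m-|B|)! \leq m!$. For the second statement, apply this to the facets inside each $A_i$.
\end{proof}

A complex $\cB$ on $[n]$ is \emph{shifted} if $B-c+y \in \cB$ whenever $c \in B \in \cB$, $y \notin B$, and $y < c$.

\begin{proposition}\label{prop:shift}
Every $k$-union complex on $[n]$ can be replaced by a shifted $k$-union complex with the same number of faces of each size and at least the same weight. If $1,\ldots,j$ are cone points, then they remain cone points.
\end{proposition}
\begin{proof}
For $y<c$, the usual compression replaces each face $B$ with $c \in B$ and $y \notin B$ by $B-c+y$, unless that set is already a face. It preserves complexes and the $k$-union property, it does not enlarge the shadow of any level, and repeating it leads to a shifted complex (see~\cite{Frankl}). The number of facets of size $b$ is the number of faces of size $b$ minus the size of the shadow of level $b+1$, so it does not decrease. If $y \leq j$, then no face moves. If $y > j$, then whether a face moves depends only on its part outside $[j]$.
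\end{proof}

We quote the following known cases, which we need only for $k \leq 5$.

\begin{proposition}\emph{\cite{DF,MR}}\label{prop:known}
A $t$-intersecting family of $S_n$ has at most $(n-t)!$ members if $t=1$, if $t=2$ and $n \geq 5$, or if $(n,t) = (8,3)$.
\end{proposition}

\noindent The last case holds because the family meets each coset of the sharply $3$-transitive group $PGL_2(7)$ at most once.

\section{Derangement Complexes}\label{sec:complex}

Let $F$ be a family of arrangements of $C$. For $c \in C$, let $F_c$ be the family of arrangements of $C-c$ obtained from the members of $F$ that begin with $c$ by deleting that symbol.

We define the \emph{derangement complex} $\cD(F)$ by induction on $|C|$. If $C = \emptyset$, then $\cD(F) := \{\emptyset\}$ when $F$ is nonempty, and $\cD(F)$ is empty otherwise. If $C \neq \emptyset$, call $c \in C$ a \emph{move} for a set $B \subseteq C$ if $B - c \in \cD(F_c)$. We put $B$ in $\cD(F)$ if one of the following holds.
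\begin{itemize}
	\item[(D1)] $B$ has a move $c \notin B$.
	\item[(D2)] $B$ has a move $c \in B$, and $B-c$ has a move $c' \neq c$.
\end{itemize}
By induction, a move for $B$ is a move for every subset of $B$, so $\cD(F)$ is a complex. It is also immediate that $G \subseteq F$ implies $\cD(G) \subseteq \cD(F)$. For example, a single arrangement has the complex $\{\emptyset\}$, and $\cD(S_n)$ consists of the proper subsets of $[n]$.

The next lemma explains the name.

\begin{lemma}\label{lem:avoid}
Let $F$ and $F'$ be families of arrangements of $C$ and $C'$, where $|C| = |C'|$. For any $B \in \cD(F)$ and $B' \in \cD(F')$, there are $\sigma \in F$ and $\tau \in F'$ that disagree at every symbol of $B \cup B'$.
\end{lemma}
\begin{proof}
We use induction on $|C|$, the case $C = \emptyset$ being trivial. Let $c$ and $d$ be moves for $B$ and $B'$ that witness (D1) or (D2).

Suppose that $c \neq d$, or that $c = d \notin B \cup B'$. Apply induction to $B-c \in \cD(F_c)$ and $B'-d \in \cD(F'_d)$, and prefix the resulting words with $c$ and $d$. When $c \neq d$, the new words also disagree at $c$ and at $d$, so in both cases we are done.

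Otherwise we may assume by symmetry that $c = d \in B$. Then (D2) supplies $c' \neq c$ with $B-c-c' \in \cD(F_{c'})$. Apply induction to this face and $B'-c \in \cD(F'_c)$, and prefix the resulting words with $c'$ and $c$. The new words also disagree at $c$ and at $c'$.
\end{proof}

In particular, $\cD(F)$ is $k$-union whenever $F \subseteq S_n$ is $t$-intersecting. We now show that a large family has a heavy complex.

\begin{theorem}\label{thm:sauer}
For every family $F$ of arrangements of a set $C$, we have
\[
	|F| \leq w(\cD(F)).
\]
\end{theorem}
\begin{proof}
The case $C = \emptyset$ is clear. By induction,
\[
	|F| = \sum_{c \in C} |F_c| \leq \sum_{(B,c)} |B|!,
\]
where $(B,c)$ ranges over the pairs in which $B$ is a facet of $\cD(F_c)$. We charge each pair to a facet of $\cD(F)$. Call a facet of $\cD(F)$ \emph{inherited} if it satisfies (D1).

Suppose first that $c$ is the only move for $B$. Then $c$ is the only move for any face $A \supseteq B$ of $\cD(F)$, and so $A-c = B$ by the maximality of $B$. The set $B+c$ satisfies neither (D1) nor (D2). Hence $B$ is an inherited facet, and it determines $c$. We charge $(B,c)$ to $B$.

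Suppose next that $B$ has a second move. By (D2), the set $B+c$ is a face, and it contains one of its own moves. Let $S \supseteq B+c$ be maximal among the faces that contain one of their own moves, and let $A \supseteq S$ be a facet. If $A$ had a move $c' \notin A$, then $c'$ would be a move for $S+c'$, and $S+c'$ would satisfy (D2). This contradicts the choice of $S$, so $A$ is not inherited. We charge $(B,c)$ to $A$.

An inherited facet $A$ receives at most one pair, which contributes $|A|!$. Any other facet $A$ receives only pairs with $B+c \subseteq A$. For each $c \in A$ the sets $B$ that occur form an antichain in $A-c$, so by Proposition~\ref{prop:cover} these pairs contribute at most $|A| \cdot (|A|-1)! = |A|!$.
\end{proof}

\section{Complexes with Two Large Faces}\label{sec:large}

In this section and the next, $k \geq 3$ and $\cB$ is a nonempty $k$-union complex on $[n]$. A face is \emph{large} if it has size $k-1$. Two shapes play a special role.
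\begin{itemize}
	\item \emph{Type I:} there is a $k$-set $Z$ such that every face not contained in $Z$ is a singleton.
	\item \emph{Type II:} there is a $(k-2)$-set $K$ such that every face, except possibly a single $2$-set, has at most one symbol outside $K$.
\end{itemize}
We abbreviate $M := (k-2)!$.

\begin{lemma}\label{lem:large}
Suppose that $\cB$ has exactly $m \geq 2$ large faces.
\begin{enumerate}
	\item If $m \geq 3$, then $w(\cB) \leq \max(U_0,U_1)$, unless $\cB$ is of type I and $t \leq k-2$.
	\item If $k \geq 5$ and $t = k-1$, then $w(\cB) \leq k! + (m-2)M + 2$. Moreover, $w(\cB) < k!$ unless $\cB$ is of type I or II.
\end{enumerate}
\end{lemma}
\begin{proof}
Write two of the large faces as $K+c_1$ and $K+c_2$ with $|K| = k-2$, and put $Z := K+c_1+c_2$. A face has at most one symbol outside each of them. Therefore every face $B$ satisfies $|B \setminus K| \leq 1$ or $B \setminus K = \{c_1,c_2\}$. All of the estimates below come from Proposition~\ref{prop:cover}.

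\medskip
\noindent\emph{Case 1: $m \geq 3$ and all large faces contain $K$.} A third large face rules out $B \setminus K = \{c_1,c_2\}$, so $\cB$ is of type II. If $K+e$ is not a face, then the faces containing $e$ lie in the sets $K-i+e$ with $i \in K$. Thus
\[
	w(\cB) \leq \bigl(m(k-1) + (t+2-m)(k-2)\bigr)M \leq U_1.
\]
For $t = k-1$ the middle expression equals $k! + (m-2)M$.

\medskip
\noindent\emph{Case 2: some large face does not contain $K$.} That face is $Z-i$ for some $i \in K$, and this forces every large face to lie in $Z$. Let $Y := \{c \in Z : Z-c \notin \cB\}$ and $u := |Y| = k-m \leq k-3$. A face that is not contained in $Z$ lies in $Y+e$ for some $e \notin Z$, since otherwise its union with some large face has size $k+1$. If $Z \in \cB$, then $Z$ is the only facet. If not, a face inside $Z$ lies in a large face or omits two symbols of $Y$. Either way,
\[
	w(\cB) \leq k! - u(k-1)! + \binom{u}{2}M + t(u+1)!.
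\]
Consider the right side at $t = k-1$. For $u=0$ it equals $k!+k-1$, and $\cB$ is of type I. For $u = 1$ it equals $k!-(k-1)!+2(k-1)$, which is at most $k!$ because $k \geq 4$, and is smaller if $k \geq 5$. For $u \geq 2$ it is at most $k! - (2k-3)M + (k-1)M < k!$.

This gives both claims for $t \leq k-1$, since $k!+k-1 \leq k!+(k-1)! = U_1$ at $t = k-1$. Each further increase of $t$ by one, with $k$ fixed, adds $(u+1)!$ to the right side and $(k-1)!$ to $U_1$.

\medskip
\noindent\emph{Case 3: $m=2$.} Only the second claim is at issue, so $k \geq 5$ and $t = k-1$. Let $V := \{i \in K : \{c_1,c_2,i\} \in \cB\}$ and $u := |V|$. Fix $e \notin Z$. Neither $K+e$ nor any $K-i+e$ with $i \in V$ is a face. So the faces containing $e$ lie in the sets $K-i+e$ with $i \in K \setminus V$ and the sets $K-i-i'+e$ with distinct $i,i' \in V$. These contribute at most
\[
	(k-2-u)M + \binom{u}{2}(k-3)! \leq (k-2-u/2)M.
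\]
Adding the two large faces and summing over the $k-1$ choices of $e$ gives at most $k! - u(k-1)M/2$.

The remaining faces contain $\{c_1,c_2\}$, lie in $V+c_1+c_2$, and have size at most $k-2$. If $u=0$, they contribute at most $2$ and $\cB$ is of type II. Otherwise they contribute at most $M$, $(k-3)M$, or $\binom{k-2}{2}M$, according as $u \leq k-4$, $u = k-3$, or $u = k-2$. Each of these is at most $u(k-3)M/2$, so $w(\cB) \leq k!-uM$.
\end{proof}

\section{Adding Cone Points}\label{sec:cones}

We treat the remaining complexes by creating cone points one at a time. Let $\cB$ be shifted. Let $j$ be the largest integer such that $1,\ldots,j$ are cone points, put $v := j+1$, and let $d$ be the largest size of a face. Let $\cC$ be the set of facets that omit $v$, let $\cC_b$ consist of those of size $b$, and put $w_b := b!\,|\cC_b|$. Since $\cB$ is shifted, any face $B \supseteq [j]$ with $B+v \notin \cB$ belongs to $\cC$.

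We call $\cB$ \emph{terminal} if $2d = k+j$ and $\cC_d \neq \emptyset$. In that case every face has at most $r := d-j = k-d$ symbols outside $[j]$, and $n-j = t+2r$, so
\begin{equation}\label{eq:terminal}
	w(\cB) \leq U_{k-d}.
\end{equation}
If $d = k$, then $\cB$ is the simplex $2^{[k]}$, which is terminal.

Assume now that $\cB$ is not terminal. Say that $B,B' \in \cC$ \emph{conflict} if $|B \cup B'| = k$. Conflicting facets cannot share a symbol $c > v$, for then the face $B-c+v$ would have a union of size $k+1$ with $B'$. Hence
\begin{equation}\label{eq:conflict}
	B, B' \text{ conflict} \quad \Rightarrow \quad B \cap B' = [j] \ \text{ and } \ |B|+|B'| = k+j.
\end{equation}
For a conflict-free set $\cX \subseteq \cC$, let $\cB_\cX$ be the complex generated by the facets of $\cB$ that contain $v$ and the sets $B+v$ with $B \in \cX$. It is $k$-union, and $1,\ldots,j+1$ are cone points of it. Put
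\[
	\cX_b := \cX \cap \cC_b, \qquad I := [d+1]-v, \qquad \delta := w(\cB_\cX) - w(\cB).
\]

\begin{lemma}\label{lem:round}
Let $\cB$ be shifted and not terminal. If $j=0$, assume that $\cB$ has at most two large faces. Then there is a conflict-free $\cX$ with the following properties.
\begin{enumerate}
	\item If $j \geq 1$, then $\delta \geq \sum_{B \in \cX \setminus \{I\}} |B|!$.
	\item If $j = 0$ and $\delta < 0$, then $d \leq k-2$, $\delta \geq -d!/2$, and $\cB_\cX$ has exactly one face of size $d+1$.
	\item If $j = 0$, $k \geq 5$, and $\cX_{k-2} \neq \emptyset$, then $\delta \geq |\cX_{k-2} \setminus \{I\}|\,M - n^2$.
\end{enumerate}
\end{lemma}
\begin{proof}
The sets $B+v$ with $B \in \cX$ are facets of $\cB_\cX$. A facet $T \ni v$ of $\cB$ remains a facet unless it lies in one of them. In that case $T = B-c+v$ for some $c \in B$ with $c > v$, because all such sets are faces of $\cB$. Let $\cT_b$ be the set of facets of size $b$ that are lost in this way. Then $\delta = \sum_b \delta_b$, where
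\[
	\delta_b := b!\,\bigl((b+1)|\cX_b| - |\cC_b| - |\cT_b|\bigr).
\]
Since $|\cT_b| \leq b\,|\cX_b|$, we always have
\begin{equation}\label{eq:crude}
	\delta_b \geq -b!\,|\cC_b \setminus \cX_b|.
\end{equation}

For $B \in \cC$, let $\rho(B)$ be the largest $i \geq 0$ such that $v+1,\ldots,v+i \in B$. Given $T = B-c+v \in \cT_b$, let $y \leq c$ be the least symbol outside $T$, and put $T^* := T-v+y$. Then $T^*$ is a face and $T^*+v$ is not, so $T^* \in \cC_b$. Moreover $v < y \leq v+\rho(T^*)$, and the pair $(T^*,y)$ determines $T$. It follows that
\begin{equation}\label{eq:whole}
	\cX_b = \cC_b \quad \Rightarrow \quad \delta_b \geq b! \sum_{B \in \cC_b} (b - \rho(B)).
\end{equation}
Each summand is at least $j$. If it equals $j$, then $B = [b+1]-v$. The set $[b+1]$ is then not a face, so $b = d$ and $B = I$. Thus all summands with $B \neq I$ are at least $j+1$.

By~\eqref{eq:conflict}, we may choose $\cX$ independently on the middle size $(k+j)/2$ and on each pair of distinct sizes with sum $k+j$.

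\medskip
\noindent\emph{The middle size.} Let $2b = k+j$ and $\cC_b \neq \emptyset$. As $\cB$ is not terminal, we have $d > b$, so $[b+1]$ is a face. Put $W := \{v+1,\ldots,b+1\}$ and $r := |W| = b-j$. Every $B \in \cC_b$ has $s(B) := |B \cap W| \geq 1$, since otherwise $|B \cup [b+1]| = k+1$.

For each $c \in W$, consider the conflict-free choice $\cX_b = \{B \in \cC_b : c \in B\}$. A member of $\cT_b$ either contains $c$ or equals $B-c+v$ for some $B \in \cX_b$. Also $|T \cap W| = s(T^*)-1$. So the sum of $|\cT_b|$ over the $r$ choices is at most
\[
	\sum_{B \in \cC_b} \bigl(s(B) + \rho(B)(s(B)-1)\bigr) \leq \sum_{B \in \cC_b} \bigl((r+1)s(B) - r\bigr).
\]
The sum of $|\cX_b|$ over the choices is $\sum_B s(B)$. Hence the sum of $\delta_b/b!$ is at least
\[
	\sum_{B \in \cC_b} \bigl((b+1)s(B) - r - (r+1)s(B) + r\bigr) = j \sum_{B \in \cC_b} s(B).
\]
Some choice therefore has $\delta_b \geq j\,b!\,|\cX_b|$, and we take it.

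\medskip
\noindent\emph{A pair of sizes.} Let $a+b = k+j$ with $a \neq b$ and $w_a \geq w_b$. Our default choice is $\cX_a = \cC_a$ and $\cX_b = \emptyset$. For $j \geq 1$, equation~\eqref{eq:whole} gives
\[
	\delta_a + \delta_b \geq w_a + a!\,|\cC_a \setminus \{I\}| - w_b \geq a!\,|\cC_a \setminus \{I\}|,
\]
which completes the proof of the first property.

Now let $j=0$. By~\eqref{eq:whole}, the default choice has $\delta_a+\delta_b \geq 0$ if $I \notin \cC_a$ or $\cC_b = \emptyset$. So assume that $I \in \cC_a$ and $\cC_b \neq \emptyset$. Then $b < a = d$. We also have $b \geq 2$, since $I = \{2,\ldots,k\}$ would force $k$ large faces. If some $B \in \cC_a$ omits the symbol $2$, then its summand in~\eqref{eq:whole} is $a \geq 2$, and again the default choice has $\delta_a+\delta_b \geq 0$.

Suppose finally that all $N$ members of $\cC_a$ contain $2$. Let $\cC'$ consist of the members of $\cC_b$ that omit $2$, and put $w' := b!\,|\cC'|$. If $w' \geq N a!/2$, take $\cX_a = \emptyset$ and $\cX_b = \cC_b$, so that
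\[
	\delta_a+\delta_b \geq b\,w' - N a! \geq 0.
\]
Otherwise take $\cX_a = \cC_a$ and $\cX_b = \cC_b \setminus \cC'$, which is conflict-free by~\eqref{eq:conflict}. Then~\eqref{eq:crude} and~\eqref{eq:whole} give
\[
	\delta_a+\delta_b \geq (N-1)a! - w' \geq (N/2-1)\,a!.
\]
This can be negative only if $N = 1$, which proves the second property.

Under the hypotheses of the third property we have $\cX_{k-2} = \cC_{k-2}$ and $d \geq k-2$. The middle size and all pairs other than $\{k-2,2\}$ then contribute nonnegatively. The claim follows from~\eqref{eq:whole} and $\delta_2 \geq -w_2 \geq -n^2$.
\end{proof}

Let $\cB$ have at most two large faces. Let $\cB^0$ be obtained from it by Proposition~\ref{prop:shift}. As long as $\cB^i$ is not terminal, let $\cB^{i+1}$ be obtained by applying Lemma~\ref{lem:round} and shifting again. Each step increases $j$, so the sequence ends at a terminal complex. Only the first step can have $j = 0$.

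\begin{proposition}\label{prop:few}
If $\cB$ has at most two large faces, then the terminal complex of this sequence has weight at least $w(\cB)$. In particular, $w(\cB) \leq \max_r U_r$.
\end{proposition}
\begin{proof}
Only the first step can lose weight. Suppose that it does, and let $d \leq k-2$ be the largest size of a face of $\cB$. The loss is at most $d!/2$, and $[d+1]$ is the only face of $\cB^1$ of size greater than $d$.

A shifted complex with this property is not terminal: either $[d+1]$ contains the current symbol $v$, or the complex is the simplex $2^{[d+1]}$ with $d+1<k$. So some later step destroys the property. Either that step enlarges the simplex to $2^{[d+2]}$, or its set $\cX$ has a member of size $d$. Such a member differs from the current set $I$, which has size $d+1$. In both cases the step gains at least $d!$. The last statement follows from~\eqref{eq:terminal}.
\end{proof}

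At the threshold we need a strict version.

\begin{proposition}\label{prop:one}
Let $k \geq 8$ and $t = k-1$. If $\cB$ has at most one large face, then $w(\cB) < k!$.
\end{proposition}
\begin{proof}
We first check that $U_r < k!$ for $2 \leq r \leq k/2$. The ratio
\[
	\frac{U_r}{k!} = \frac{1}{r!}\prod_{i=0}^{r-1} \frac{k-1+2r-i}{k-i}
\]
decreases with $k$. At $k=8$ it equals $55/56$, $286/336$, and $1365/1680$ for $r = 2,3,4$. At $k = 2r$ it equals $(4r-1)!/((3r-1)!\,(2r)!)$. Passing from $r$ to $r+1$ multiplies this by
\[
	\frac{4(4r+3)(4r+1)}{3(3r+2)(3r+1)(r+1)} \leq \frac{8}{3(r+1)} < 1.
\]

Now let $i$ be the largest index such that each of $\cB^0,\ldots,\cB^i$ has at most one large face. By Lemma~\ref{lem:round} we have $w(\cB) \leq w(\cB^i) + M/2$. If $\cB^i = 2^{[k-1]}$, we are done. Otherwise the large face of $\cB^i$, if there is one, contains $v$, so $\cC_{k-1} = \emptyset$. If $\cB^i$ is terminal, then $d \leq k-2$, and $w(\cB) \leq U_{k-d} < k!$ by Proposition~\ref{prop:few} and~\eqref{eq:terminal}.

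In the remaining case $\cB^{i+1}$ has $m \geq 2$ large faces, and the new ones come from $\cX_{k-2}$. If $\cB^i$ has a large face, then $|I| = k-1$ and $|\cX_{k-2}| = m-1$. If it has none, then $|\cX_{k-2}| = m$. So in either case $|\cX_{k-2} \setminus \{I\}| \geq m-1$. We conclude that
\[
	w(\cB^{i+1}) \geq w(\cB) + (m-1)M - M/2.
\]
For $j \geq 1$ this is the first property in Lemma~\ref{lem:round}. For $j=0$ it is the third, since then $i = 0$ and $n^2 \leq M/2$. Comparing with Lemma~\ref{lem:large} gives $w(\cB) \leq k! - M/2 + 2 < k!$.
\end{proof}

\section{Splitting a Family at a Symbol}\label{sec:split}

Complexes of types I and II can have weight above $k!$, so we return to the permutations. Let $F \subseteq S_n$ be $t$-intersecting. A \emph{split of $F$ at the symbol $e$} is a partition $F = G \sqcup G'$ according to whether the position of $e$ lies in some given set. Every member of $G$ disagrees with every member of $G'$ at $e$, so Lemma~\ref{lem:avoid} gives
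\begin{equation}\label{eq:split}
	|B \cup B' \cup \{e\}| \leq k \quad \text{ for all } B \in \cD(G) \text{ and } B' \in \cD(G').
\end{equation}
Both complexes lie in $\cD(F)$, and we bound $|G|$ and $|G'|$ by combining Theorem~\ref{thm:sauer} with Proposition~\ref{prop:cover}.

\begin{lemma}\label{lem:home}
Suppose that $3s < |F|$ and that every split of $F$ at $e$ has a part with at most $s$ members. Then all but at most $s$ members of $F$ have $e$ in one common position.
\end{lemma}
\begin{proof}
Otherwise each position holds $e$ in at most $s$ members. Adding positions one at a time, we reach a split with $s < |G| \leq 2s$, and then $|G'| > s$ as well.
\end{proof}

\noindent We call this position the \emph{home} of $e$. Distinct symbols have distinct homes, since each home is used by a majority of $F$.

\begin{lemma}\label{lem:typeI}
Let $k \geq 6$ and $t \leq k-1$. If $|F| \geq k!$ and $\cD(F)$ is of type I, then $F$ is a $t$-coset.
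\end{lemma}
\begin{proof}
Split $F$ at a symbol $e \notin Z$, with $|G| \geq |G'|$. By~\eqref{eq:split}, a face of $\cD(G)$ and a face of $\cD(G')$ never cover $Z$.

If $\cD(G)$ had no face of size $k-2$, we would have $|G| \leq \binom{k}{3}(k-3)!+t < k!/2$. So it has one, and every face of $\cD(G')$ omits one of two fixed symbols of $Z$. Hence $|G'| \leq 2(k-1)!+t$, and
\[
	|G| \geq (k-2)(k-1)! - t > k!/2 + t = (k-1)! + \binom{k-1}{2}(k-2)! + t.
\]
It follows that $\cD(G)$ has two large faces. Every face of $\cD(G')$ then omits both of two fixed symbols of $Z$, so $|G'| \leq s := (k-2)!+t$.

By Lemma~\ref{lem:home}, each symbol outside $Z$ has a home. Let $Q$ be the $t$-coset in which all of them are at home. Then
\[
	|F \setminus Q| \leq ts \leq (k-1)!+(k-1)^2 < 0.36\,k! \leq d_k.
\]
A permutation $\tau \in F \setminus Q$ would disagree with at least $d_k$ members of $Q$ at more than $k$ symbols, which would give $|F| < k!$. Thus $F \subseteq Q$, and so $F = Q$.
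\end{proof}

\begin{lemma}\label{lem:typeII}
Let $k \geq 8$ and $t = k-1$. If $\cD(F)$ is of type II, then $|F| < k!$.
\end{lemma}
\begin{proof}
Suppose that $|F| \geq k! = k(k-1)M$. Put $P := [n] \setminus K$, so that $|P| = k+1$. For $H \subseteq F$ and $c \in P$, let
\[
	\cL_c(H) := \{A \subseteq K : A+c \in \cD(H)\},
\]
and let $\ell_c(H) \leq (k-1)M$ be the weight of the complex generated by these sets $A+c$.

Split $F$ at a symbol $e \in P$, with $|G| \geq |G'|$. Covering the faces inside $K+e$ and the exceptional $2$-set separately, we get
\begin{equation}\label{eq:links}
	|H| \leq (k-1)M + 2 + \sum_{c \in P-e} \ell_c(H) \quad \text{ for } H = G, G'.
\end{equation}
For distinct $c,c' \in P-e$, equation~\eqref{eq:split} shows that a face of $\cL_c(G)$ and a face of $\cL_{c'}(G')$ never cover $K$.

Consider the three properties of $\cL_c(G)$ in the table below. If a property fails, then $\ell_c(G) \leq \beta M$. If it holds, then $\ell_{c'}(G') \leq \gamma$ for all $c' \in P-e-c$.
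\[
\renewcommand{\arraystretch}{1.25}
\begin{array}{l|c|c|c}
	\text{property of } \cL_c(G) & \beta & \gamma & L \\ \hline
	\text{has a face of size } k-4 & (k-4)/6 & 2M & k(k-1)/2 \\
	\text{has a face of size } k-3 & (k-3)/2 & M & k^2-4k+1 \\
	\text{has three faces of size } k-3 & (k-2)/2 & (k-4)! & k^2-3k+1
\end{array}
\]
The values of $\beta$ come from the covering bounds
\[
	\binom{k-2}{3}(k-4)!, \qquad \binom{k-2}{2}(k-3)!, \qquad 2M + \binom{k-4}{2}(k-3)!,
\]
where the last uses $k \geq 8$. The values of $\gamma$ hold because the faces of $\cL_{c'}(G')$ must omit, respectively, one of two fixed symbols, one fixed symbol, or three fixed symbols of $K$.

We go through the rows in order, showing that $|G| \geq LM-2$ in each. For the first row this holds because $|G| \geq |F|/2$. In any row, if fewer than two symbols $c \in P-e$ had the property, then~\eqref{eq:links} would give $|G| \leq (k-1)(2+\beta)M+2$. This is impossible, as $L - (k-1)(2+\beta)$ takes the values
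\[
	\frac{(k-1)(k-4)}{3}, \qquad \frac{k^2-8k+3}{2}, \qquad \frac{k^2-7k+4}{2},
\]
all of which exceed $1$. So two symbols have the property, and $\ell_{c'}(G') \leq \gamma$ for every $c' \in P-e$. By~\eqref{eq:links} we have $|G'| \leq (k-1)M + 2 + k\gamma$, which yields the bound on $|G|$ for the next row. The last row gives
\[
	|G'| \leq s := (k-1)M + k(k-4)! + 2.
\]

By Lemma~\ref{lem:home}, each symbol of $P$ has a home. Let $N_i$ count the members of $F$ in which exactly $i$ symbols of $P$ are away from home. Then $N_0 \leq M$, and counting such symbols over all members gives
\[
	2|F| - 2N_0 - N_1 \leq (k+1)s < (k^2+2)M.
\]
Here we used $k(k+1)(k-4)! \leq 2.4\,M$. Therefore
\begin{equation}\label{eq:N1}
	N_1 > (k^2-2k-4)M.
\end{equation}

In $S_n$ there are $(k+1)(k-2)M$ permutations with exactly one symbol of $P$ away from home. Suppose that some $\tau \in F$ has two symbols $c,c' \in P$ away from home. For each $e \in P-c-c'$, consider the coset in which all of $P-e$ is at home. At least $d_{k-1}$ of its members disagree with $\tau$ on all of $K+e$. They also disagree with $\tau$ at $c$ and $c'$, so they are not in $F$. At least $d_{k-1} - M \geq 1.5\,M$ of them have $e$ away from home. Hence
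\[
	N_1 \leq (k+1)(k-2)M - 1.5\,(k-1)M \leq (k^2-2k-4)M,
\]
contrary to~\eqref{eq:N1}. So there is no such $\tau$, and $|F| = N_0+N_1 \leq (k^2-k-1)M < k!$, a contradiction.
\end{proof}

\section{Proofs of Theorems~\ref{thm:main} and~\ref{thm:all} and Corollary~\ref{cor:three}}\label{sec:proofs}

In each proof, $F$ is a nonempty $t$-intersecting family. By Lemma~\ref{lem:avoid} and Theorem~\ref{thm:sauer}, the complex $\cD(F)$ is $k$-union and has weight at least $|F|$.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
If $k \leq 1$, then $|F| = 1$. If $k=2$, then distinct members differ by a transposition and have opposite signs, so $|F| \leq 2$. Let $k \geq 3$. By Lemma~\ref{lem:large} and Proposition~\ref{prop:few}, the bound holds unless $\cD(F)$ is of type I and $t \leq k-2$. In that case $|F| \leq k! = U_0$, by Lemma~\ref{lem:typeI} if $k \geq 6$ and by Proposition~\ref{prop:known} if $k \leq 5$.
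\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
For $k \leq 2$ we have just seen that $|F| \leq k! = |F_{n,t,0}|$. For $k \geq 3$ we have $k-r \geq 2$. Counting the members of $F_{n,t,r}$ that fix exactly $t+r$ points gives
\[
	|F_{n,t,r}| \geq \binom{t+2r}{r} d_{k-r} \geq U_r/3. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The hypothesis $n \geq 2t+1$ says that $t \leq k-1$. Adjoining a common fixed point to all members of $F$ increases $n$ and $t$ by one and preserves $k$. The new family is a coset only if $F$ is one.

Let $k \geq 8$ and $|F| \geq k!$. By the previous remark, we may assume that $t = k-1$. Proposition~\ref{prop:one} shows that $\cD(F)$ has at least two large faces, so by Lemma~\ref{lem:large} it is of type I or II. Lemma~\ref{lem:typeII} excludes type II, and Lemma~\ref{lem:typeI} shows that $F$ is a $t$-coset.

For $k = 6,7$, the excluded pairs are those with $t = k-1$, so we may assume that $t = k-2$. The numbers $U_0,\ldots,U_3$ are then $720, 720, 672, 720$ for $k=6$ and $5040, 5040, 4320, 3960$ for $k=7$, and Theorem~\ref{thm:all} applies. For $k \leq 5$, every pair that is not excluded is covered by Proposition~\ref{prop:known}.
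\end{proof}

\section{Eigenvalue Bounds for the $t$-Derangement Graph}\label{sec:eigs}

Let $\chi^\lambda$ be the irreducible character of $S_n$ indexed by $\lambda \vdash n$. Let $f^{\lambda/\mu}$ be the number of standard Young tableaux of shape $\lambda/\mu$, and put $f^\lambda := f^{\lambda/\emptyset}$. By the branching rule~\cite{Sagan}, the multiplicity of $\chi^\mu$ in the restriction of $\chi^\lambda$ to $S_{|\mu|}$ is $f^{\lambda/\mu}$.

\begin{proof}[Proof of Proposition~\ref{prop:theta}]
Here $n = 2k-1$ and $k \geq 4$. The cosets show that $\vartheta(\Gamma_n^t) \geq k!$, so suppose that equality holds. Since $\Gamma_n^t$ is vertex-transitive, its complement has Lov\'asz number $n!/k!$~\cite{Lovasz}. Thus there is a positive semidefinite matrix of trace $1$ and entry sum $n!/k!$ that vanishes on all pairs of distinct nonadjacent vertices of $\Gamma_n^t$.

Averaging over left and right translations and rescaling, we obtain a class function $\psi = \sum_\lambda a_\lambda \chi^\lambda$ with $a_\lambda \geq 0$, $a_{(n)} = 1$, and $\psi(1) = k!$. It vanishes on all other permutations with at least $t$ fixed points. Its restriction to $S_k$ is therefore the regular character, that is,
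\begin{equation}\label{eq:regular}
	\sum_{\lambda \vdash n} a_\lambda f^{\lambda/\mu} = f^\mu \quad \text{ for all } \mu \vdash k.
\end{equation}
Taking $\mu = (k)$ shows that $a_\lambda = 0$ for $k \leq \lambda_1 < n$. Taking $\mu = (k-1,1)$ then gives
\[
	\sum_{\nu \vdash k,\ \nu_1 \leq k-1} a_{(k-1,\nu)} f^\nu = k-1.
\]

Now put $\mu := (k-2,2)$ and $\mu' := (k-2,1,1)$, so that $f^\mu = k(k-3)/2$ and $f^\mu+f^{\mu'} = k^2-3k+1$. Let $\lambda = (k-1,\nu)$. If $\nu_1 \leq k-2$, then the cell $(1,k-1)$ is isolated in both skew shapes, and $f^{\lambda/\mu}+f^{\lambda/\mu'} = (k-1)f^\nu$. The only other case is $\nu = (k-1,1)$. There $f^{\lambda/\mu} = (k-1)(k-3)$ and $f^{\lambda/\mu'} = k-2$, so their sum is $(k-1)f^\nu - k$.Write $a := a_{(k-1,k-1,1)}$. Adding~\eqref{eq:regular} for $\mu$ and $\mu'$ yields
\[
	(k-1)^2 - ak \leq k^2-3k+1,
\]
so $a \geq 1$. Then~\eqref{eq:regular} for $\mu$ alone gives $(k-1)(k-3) \leq k(k-3)/2$, which is false for $k \geq 4$.
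\end{proof}

\section{Future Work and Open Questions}

For the pairs $(7,3)$, $(9,4)$, $(11,5)$, and $(13,6)$, Theorem~\ref{thm:all} gives the bounds $42$, $168$, $990$, and $5760$. The conjectured values are $24$, $120$, $720$, and $5040$. By Proposition~\ref{prop:theta}, no ratio bound is tight in any of these cases.

For $n \leq 2t$, the exact conjecture remains open below the constant $n_0$ of~\cite{KKLS}. What separates $U_r$ from $|F_{n,t,r}|$ is the overlap between the cosets that make up a Frankl family, and the weight of a complex does not see this overlap. The splits of Section~\ref{sec:split} recover it for $r=1$ at the threshold. Doing so for every $r$ would be a natural way to remove the factor $3$ from Corollary~\ref{cor:three}.

Finally, Proposition~\ref{prop:theta} raises a purely spectral question: what is the least $n > 2t+1$ with $\vartheta(\Gamma_n^t) = (n-t)!$? The groups $PGL_2(7)$ and $M_{12}$ show that the answer is $2t+2$ for $t = 3$ and $t=5$. The eigenvalue formulas of~\cite{Lindzey} may help to decide whether this holds for all $t \geq 3$.

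\end{document}
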